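# SIMPLY CONNECTED ARITHMETICAL SURFACE SINGULARITIES WITHOUT REGULAR COVERING

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

Let $(R,M,k)$ be a complete normal local domain of dimension two, with $k$ algebraically closed, and let $U:=\operatorname{Spec}R\setminus\{M\}$. A *regular covering* of $R$ is a finite extension $R\subseteq S$ with $S$ a regular local ring. By purity of the branch locus, the punctured spectrum of such an $S$ dominates every connected étale covering of $U$. Hence
$$
R \text{ has a regular covering}\ \Longrightarrow\ \pi_1(U)\text{ is finite}. \tag{0.1}
$$

If $k$ has characteristic zero, the converse follows from the theorem of D. Mumford [Mu], in the algebraic form due to H. Flenner [F]: $R$ is regular as soon as $\pi_1(U)$ is trivial. That theorem fails in characteristic $p>0$. M. Artin [A] asked whether the converse of (0.1) nevertheless remains true, and proved it for rational double points (see also the introduction of [EV]). His coverings were refined by Y. Matsumoto [Ma]. H. Esnault and E. Viehweg [EV] obtained a regular covering under the stronger assumption that the local Nori fundamental group scheme is trivial.

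This article deals with Artin's question for arithmetical surfaces, that is, for $R$ of mixed characteristic $(0,p)$. The closest earlier result known to us is positive: J. Carvajal-Rojas, L. Ma, T. Polstra, K. Schwede and K. Tucker construct regular coverings of all rational double points of mixed characteristic with $p>5$ ([CMPST] theorem A).

We show in theorem **III.4** that the answer is negative for every $p$. Let $V$ be any complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\varpi$ and uncountable algebraically closed residue field. For suitable integers $a,d$ and a generic form $f$ of degree $d$, the ring
$$
R:=V[[x,y]]/\big(f(x,y)+\varpi y^a-\varpi^p\big) \tag{0.2}
$$
is normal, has trivial local fundamental group, and has no regular covering. Its special fiber is a reduced union of $d$ lines. There is no condition on the ramification of $V$. In particular $V$ may be a ring of Witt vectors, in which case $p\notin M^2$.

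The ring $R$ has neither a Frobenius map nor a derivative with respect to $\varpi$, and both halves of the proof have to get around this. In section II, a regular covering is shown to yield an *approximate* solution of $z^p-y^az=\overline f(x,y)$ in $k[[s,t]]$. Such a solution is so close to a $p$-th power that its $p$-th root can be extracted without loss of precision. This starts an infinite descent.

In section III, we map $R$ to the completion of an infinite tower of regular rings. The map is not $V$-linear: it moves all Teichmüller digits of the coefficients of $f$ at once. It splits every étale covering of $U$. One concludes by examining a component of the special fiber, following Artin's argument for totally ramified coverings ([A] corollary 1.2; see also [IS]).

The size of $k$ is needed for generic forms to exist. We do not decide the question for $k=\overline{\mathbb F}_p$, nor for rational singularities.

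## I THE SINGULARITY ATTACHED TO A GENERIC FORM

This section fixes the notation, checks normality and states the known theorems to be used.

Throughout, $k$ is an uncountable algebraically closed field of characteristic $p>0$, and $V$ is a complete discrete valuation ring of characteristic zero with uniformizer $\varpi$ and residue field $k$. A bar denotes reduction modulo $\varpi$.

Every element of $V$ is uniquely a sum $\sum_{n\ge0}[b_n]\varpi^n$, where $b_n\in k$ and $[\,\cdot\,]$ is the Teichmüller lift. We call the $b_n$ its *digits*. We have $V=W(k)[\varpi]$, and we fix a countable algebraically closed subfield $k_0\subset k$ such that the Eisenstein polynomial of $\varpi$ has coefficients in $W(k_0)$.

Choose a power $m$ of $p$ and define $a,d$ as follows:
$$
m\geq 3p+3,\qquad a:=(p-1)m,\qquad d:=pm-p-1. \tag{1.1}
$$
Thus $p$ divides $a$ and does not divide $d$.

**I.1 DEFINITION.** *A form of degree $d$ in $k[X,Y]$ is generic if its $d+1$ coefficients are algebraically independent over $\mathbb F_p$. A form*
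$$
f=\sum_{i=0}^d c_iX^iY^{d-i}\in V[X,Y],\qquad c_i=\sum_{n\geq0}[c_{i,n}]\varpi^n,
$$
*is generic if all the digits $c_{i,n}$ are algebraically independent over $k_0$.*

Generic forms exist because $k$ has infinite transcendence degree over $k_0$. We fix a generic $f\in V[X,Y]$ and let
$$
F:=f(x,y)+\varpi y^a-\varpi^p,\qquad R:=V[[x,y]]/(F). \tag{1.2}
$$
Then $(x,y)$ is a system of parameters of $R$. The form $\overline f$ is generic, so
$$
\overline f=\overline c_d\prod_{j=1}^d(X-\lambda_jY), \tag{1.3}
$$
with $\overline c_d\neq0$ and pairwise distinct $\lambda_j\in k$.

**I.2 PROPOSITION.** *The ring $R$ is a normal domain of dimension two, flat over $V$.*

*Proof.* Since $\overline F=\overline f\neq0$, $R$ is a hypersurface ring flat over $V$. It suffices to prove that $R_{\mathfrak p}$ is regular for each prime $\mathfrak p$ of height one. If $\varpi\in\mathfrak p$, then $\varpi$ generates $\mathfrak pR_{\mathfrak p}$, because $R/\varpi R$ is reduced.

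Assume that $\varpi\notin\mathfrak p$ and that $R_{\mathfrak p}$ is not regular. Then $F$ and its two partial derivatives vanish in the domain $R/\mathfrak p$, which is finite over $V$. Let $v$ be the valuation of its fraction field with $v(\varpi)=1$. In $R/\mathfrak p$ we have
$$
f_X(x,y)=0,\qquad f_Y(x,y)=-a\varpi y^{a-1}. \tag{1.4}
$$
Euler's identity and $F=0$ give $d\varpi^p=(d-a)\varpi y^a$, so $v(y)=1/m$.

By (1.3) and since $p\nmid d$, the forms $\overline f_X,\overline f_Y$ have no common zero on $\mathbb P^1_k$. Hence
$$
\min\{v(f_X(x,y)),v(f_Y(x,y))\}=(d-1)\min\{v(x),v(y)\}\leq\frac{d-1}{m}.
$$
By (1.4) the left hand side is at least $1+(a-1)/m=(pm-1)/m$, a contradiction. $\square$

Besides Zariski–Nagata purity ([SGA2] X.3.4), we use the following three theorems.

**I.3 PROPOSITION (Briançon–Skoda theorem, [LS]).** *Let $\mathfrak a$ be an ideal generated by two elements in a regular local ring. For every $n\geq1$, the integral closure of $\mathfrak a^{n+1}$ is contained in $\mathfrak a^n$.*

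**I.4 PROPOSITION (Hartshorne–Lichtenbaum, [H] theorem 3.1).** *Let $R'$ be a complete Noetherian local domain of dimension two and $\mathfrak q$ a prime with $\dim R'/\mathfrak q=1$. Then*
$$
H^1(\operatorname{Spec}R'\setminus \mathrm V(\mathfrak q),\mathcal O)=H^2_{\mathfrak q}(R')=0.
$$

**I.5 PROPOSITION (Elkik, Gabber).** *Let $(C,I)$ be a Henselian pair with $I$ finitely generated, and let $\widehat C$ be the $I$-adic completion of $C$. Pull-back is an equivalence from finite étale coverings of $\operatorname{Spec}C\setminus \mathrm V(I)$ to finite étale coverings of $\operatorname{Spec}\widehat C\setminus \mathrm V(I\widehat C)$.*

The Noetherian case of **I.5** goes back to [E]. We need it for a non-Noetherian ring $C$; see [GR] §15.7 and [ILO] exposé XX, §4.

## II EXTRACTING $p$-TH ROOTS

Let $S_0:=k[[s,t]]$. Its Frobenius map is finite and free of rank $p^2$. So for an ideal $J$ of finite colength and $h\in S_0$,
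$$
h^p\in J^{[p]}\Longrightarrow h\in J,\qquad \operatorname{length}(S_0/J^{[p]})=p^2\operatorname{length}(S_0/J). \tag{2.1}
$$
We use the convention $\mathfrak a^i=S_0$ for $i\leq0$.

**II.1 LEMMA.** *Let $\phi\in k[X,Y]$ be generic, let $(x,y)$ be a system of parameters of $S_0$, and put $\mathfrak a:=(x,y)$. Let $0\leq j\leq pm$ and let $\alpha,\beta,\gamma\in S_0$ satisfy*
$$
\alpha\,\phi_X(x,y)+\beta\,\phi_Y(x,y)+\gamma\,y^a\in\mathfrak a^j.
$$
*Then $\alpha,\beta\in\mathfrak a^{j-d+1}$ and $\gamma\in\mathfrak a^{j-a}$.*

*Proof.* We first show that for $i\leq pm-1$ the linear map
$$
k[X,Y]_{i-d+1}^{\oplus2}\oplus k[X,Y]_{i-a}\longrightarrow k[X,Y]_i,\qquad (A,B,C)\mapsto A\phi_X+B\phi_Y+CY^a \tag{2.2}
$$
is injective. Multiplying by a power of $X$, we may assume that $i=pm-1$, so that $A$ and $B$ have degree $p+1$. The maximal minors of (2.2) are polynomials over $\mathbb F_p$ in the coefficients of $\phi$. It is therefore enough to prove injectivity for one form of degree $d$.

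Take $X^d+X^{d-2p-1}Y^{2p+1}$. Its partial derivatives have $Y$-adic orders $0$ and $2p$. Their products with the monomials of degree $p+1$ have orders
$$
0,1,\dots,p+1\qquad\text{and}\qquad 2p,2p+1,\dots,3p+1.
$$
These are pairwise distinct and smaller than $a$. So the products are linearly independent modulo $Y^a$, which proves injectivity.

As $(x,y)$ is a regular sequence, $\operatorname{gr}_{\mathfrak a}S_0=(S_0/\mathfrak a)\otimes_kk[X,Y]$. We now use induction on $j$, the case $j=0$ being trivial. By the case $j-1$, we have $\alpha,\beta\in\mathfrak a^{j-d}$ and $\gamma\in\mathfrak a^{j-1-a}$. Their classes in these degrees lie in the kernel of (2.2) for $i=j-1$, tensored with $S_0/\mathfrak a$. Hence these classes vanish. $\square$

The next lemma is an elementary form of Cartier descent.

**II.2 LEMMA.** *Let $J\subseteq S_0$ be an ideal stable under $\partial_s$ and $\partial_t$. If $\partial_sh,\partial_th\in J$, then $h$ is congruent modulo $J$ to a $p$-th power.*

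*Proof.* Write $h=\sum_{0\leq i,j<p}h_{ij}^ps^it^j$. For $(i,j)\neq(0,0)$ in this range, $\partial_s^i\partial_t^jh$ belongs to $J$. It is the sum of $i!\,j!\,h_{ij}^p$ and an $S_0$-linear combination of the $h_{i'j'}^p$ with $i'+j'>i+j$. By descending induction on $i+j$, we get $h_{ij}^p\in J$ for all $(i,j)\neq(0,0)$. So $h\equiv h_{00}^p$ modulo $J$. $\square$

**II.3 PROPOSITION.** *Let $\phi\in k[X,Y]$ be generic, let $(x,y)$ be a system of parameters of $S_0$, and let $z\in S_0$. Then*
$$
z^p-y^az-\phi(x,y)\notin(x,y)^{pm}.
$$

*Proof.* Suppose not. Among all counterexamples $(\phi,x,y,z)$, choose one for which $\mathfrak a:=(x,y)$ has the least colength. Let
$$
G:=z^p-y^az-\phi(x,y)\in\mathfrak a^{pm}.
$$
For $\partial\in\{\partial_s,\partial_t\}$ we have, since $p\mid a$,
$$
-\partial G=\phi_X(x,y)\,\partial x+\phi_Y(x,y)\,\partial y+y^a\,\partial z .
$$
As $\partial G\in\mathfrak a^{pm-1}$, lemma **II.1** gives $\partial x,\partial y\in\mathfrak a$. So $\mathfrak a$ and all its powers are stable under both derivations, and in fact $\partial G\in\mathfrak a^{pm}$. A second application of lemma **II.1** gives
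$$
\partial x,\ \partial y\in\mathfrak a^{p+2},\qquad \partial z\in\mathfrak a^m .
$$
By lemma **II.2**, there are $p$-th powers $x'=x_1^p$, $y'=y_1^p$, $z'=z_1^p$ with
$$
x-x',\ y-y'\in\mathfrak a^{p+2},\qquad z-z'\in\mathfrak a^m. \tag{2.3}
$$
By Nakayama's lemma, $\mathfrak a=(x',y')=\mathfrak a_1^{[p]}$, where $\mathfrak a_1:=(x_1,y_1)$.

From (2.3), and because $m$ is a power of $p$, we get
$$
\begin{aligned}
\phi(x,y)-\phi(x',y')&\in\mathfrak a^{(d-1)+(p+2)}=\mathfrak a^{pm},\\
z^p-z'^p=(z-z')^p&\in\mathfrak a^{pm},\\
y^a(z-z')&\in\mathfrak a^{a+m}=\mathfrak a^{pm},\\
y^a-y'^a=(y^{p-1}-y'^{\,p-1})^m&\in\mathfrak a^{pm}.
\end{aligned}
$$
Let $\phi_1$ be the form whose coefficients are the $p$-th roots of those of $\phi$. It is again generic, and the four inclusions show that
$$
\big(z_1^p-y_1^az_1-\phi_1(x_1,y_1)\big)^p=z'^p-y'^az'-\phi(x',y')\in\mathfrak a^{pm}=(\mathfrak a_1^{pm})^{[p]}.
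$$
By (2.1), $(\phi_1,x_1,y_1,z_1)$ is a counterexample, and the colength of $\mathfrak a_1$ is that of $\mathfrak a$ divided by $p^2$. This contradicts minimality. $\square$

We now return to mixed characteristic. Reducing the equation modulo $\varpi$ would by itself lose the term $\varpi y^a$. The following proof keeps it, by first lifting a regular covering to a power series ring over $V$.

**II.4 PROPOSITION.** *The ring $R$ has no regular covering.*

*Proof.* Let $R\subseteq S$ be one. Then $S$ is complete, of dimension two and with residue field $k$, and $\mathfrak a:=(x,y)S$ has finite colength. We have
$$
\varpi^p-y^a\varpi-f(x,y)=0
$$
with $a\geq(p-1)(m-2)$ and $d\geq p(m-2)$. So $\varpi$ is integral over $\mathfrak a^{m-2}$, and proposition **I.3** gives
$$
\varpi\in\mathfrak a^n,\qquad n:=m-3\geq2 .
$$

Let $D:=V[[s,t]]\to S$ be the surjection of $V$-algebras sending $s,t$ to a regular system of parameters. Choose preimages $\tilde x,\tilde y\in(s,t)D$ of $x,y$ and put $\mathfrak b:=(\tilde x,\tilde y)$. Choose a preimage $\tilde z\in\mathfrak b^n$ of $\varpi\in S$.

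The element $E:=\varpi-\tilde z$ of $D$ maps to zero in $S$. It is a regular parameter of $D$, because $\tilde z\in(s,t)^2$. So $D/(E)$ is a domain of dimension two, and $S=D/(E)$. It follows that
$$
\tilde z^p-\tilde y^a\tilde z-f(\tilde x,\tilde y)=\beta E\qquad\text{for some }\beta\in D. \tag{2.4}
$$

The left hand side of (2.4) lies in $\mathfrak b^{pn}$. The system of parameters $(\tilde x,\tilde y,E)$ of $D$ is a regular sequence. Hence $E$ is a nonzerodivisor on each of the free $D/\mathfrak b$-modules $\mathfrak b^i/\mathfrak b^{i+1}$, and therefore on $D/\mathfrak b^{pn}$. We conclude that $\beta\in\mathfrak b^{pn}$.

Let $x_0,y_0,z_0$ be the images of $\tilde x,\tilde y,\tilde z$ in $D/\varpi D=S_0$. Then $S_0/(x_0,y_0)=S/\mathfrak a$, so $(x_0,y_0)$ is a system of parameters. Reducing (2.4) modulo $\varpi$ gives
$$
z_0^p-y_0^az_0-\overline f(x_0,y_0)=-\overline\beta z_0\in(x_0,y_0)^{(p+1)n}.
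$$
By (1.1) we have $(p+1)(m-3)\geq pm$. This contradicts proposition **II.3**. $\square$

## III MOVING THE COEFFICIENTS

Let $u,y$ be variables, and let $\Lambda$ be the $(\varpi,u,y)$-adic completion of $V[u^{1/p^\infty},y^{1/p^\infty}]$. Its elements are the sums
$$
\sum w_{\mu\nu}u^\mu y^\nu,\qquad \mu,\nu\in\mathbb Z[1/p]_{\geq0},\quad w_{\mu\nu}\in V,
$$
in which, for each $n$, only finitely many terms have $\mu+\nu<n$ and $w_{\mu\nu}\notin\varpi^nV$. The ring $\Lambda$ is $\varpi$-adically complete and has no $\varpi$-torsion.

The quotient $P:=\Lambda/\varpi\Lambda$ consists of the series over $k$ having finitely many terms below any given degree. It is perfect. It is a Henselian local ring with residue field $k$, because it is $(u,y)$-adically complete and every series without constant term is nilpotent modulo $(u,y)$.

By [S] II, §§4–5, there is a unique multiplicative section $[\,\cdot\,]:P\to\Lambda$, and it extends to a ring homomorphism $W(P)\to\Lambda$. Every element of $\Lambda$ is uniquely a sum $\sum[h_n]\varpi^n$ with digits $h_n\in P$.

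Let $\theta$ be the endomorphism of $\Lambda$ which deletes all terms with $\mu>0$. We also write $\theta$ for the induced endomorphism of $P$. Its image $O\subset P$ is the $y$-adic completion of the perfect closure of $k[[y]]$. By uniqueness of digits, $\theta$ acts on $\Lambda$ digit by digit.

**III.1 LEMMA.** *Let $\varepsilon_0,\dots,\varepsilon_d\in\Lambda$ satisfy $\theta(\varepsilon_i)=0$. There is a ring homomorphism $\iota:V\to\Lambda$ such that*
$$
\iota(\varpi)=\varpi,\qquad \iota(c_i)=c_i+\varepsilon_i\quad(0\leq i\leq d),\qquad \theta\circ\iota=\mathrm{id}_V .
$$

*Proof.* Let $c'_{i,n}\in P$ be the digits of $c_i+\varepsilon_i$. Then $\theta(c'_{i,n})=c_{i,n}$. Since $f$ is generic, the $c_{i,n}$ are part of a transcendence basis $\mathcal B$ of $k$ over $k_0$.

Define a $k_0$-algebra map $\overline\iota:k_0[\mathcal B]\to P$ by sending $c_{i,n}$ to $c'_{i,n}$ and fixing the other elements of $\mathcal B$. Then $\theta\overline\iota$ is the inclusion. In particular nonzero elements go to units, so $\overline\iota$ extends to $K:=k_0(\mathcal B)$.

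By Hensel's lemma, $\overline\iota$ extends uniquely to the separable closure $K^s\subseteq k$ as a lifting of the inclusion of $K^s$ in the residue field. The uniqueness in Hensel's lemma shows that $\theta\overline\iota$ is still the inclusion. Finally, $k$ is purely inseparable over $K^s$ and $P$ is perfect, so $\overline\iota$ extends to $k$ with the same property.

The composite $W(k)\to W(P)\to\Lambda$ induced by $\overline\iota$ is $W(k_0)$-linear, so it fixes the Eisenstein polynomial of $\varpi$. It therefore extends to $\iota:V\to\Lambda$ with $\iota(\varpi)=\varpi$. We have
$$
\iota\Big(\sum[b_n]\varpi^n\Big)=\sum[\overline\iota(b_n)]\varpi^n,
$$
which gives the remaining assertions. $\square$

Let $\lambda:=\lambda_1$ in (1.3), and put $x:=u+[\lambda]y\in\Lambda$. Then
$$
\overline f(x,y)=\sum_{i=1}^db_iu^iy^{d-i},\qquad b_i\in k,
$$
with no term of index $0$. Set
$$
g:=\sum_{i=1}^d[b_i^{1/p}]\,u^{i/p}y^{(d-i)/p}.
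$$
This element is divisible by $u^{1/p}$. It lies in the ideal $(u,y)$, because $d/p\geq2$. Moreover
$$
g^p=f(x,y)+\varpi h, \tag{3.1}
$$
where $h\in V[u^{1/p},y^{1/p}]$ is homogeneous of degree $d$.

For each power $q\geq p$ of $p$, define
$$
S_q:=V[[u^{1/q},y^{1/q}]]/(\varpi-g).
$$
This is a complete regular local ring with regular system of parameters $(u^{1/q},y^{1/q})$ and residue field $k$. Let $S_\infty:=\varinjlim S_q$, and let $T$ be its completion with respect to $I:=(u,y)=(x,y)$. Put
$$
T^\circ:=\operatorname{Spec}T\setminus \mathrm V(IT).
$$

Since $\varpi=g\in I$ in $S_\infty$, there is a natural map $\Lambda\to T$. It is surjective modulo $I$, hence surjective by completeness. The maps $S_q\to k[[y^{1/q}]]$ which kill $\varpi$ and $u^{1/q}$ induce a surjection $T\to O$ compatible with $\theta$. We denote its kernel by $\mathfrak P\in T^\circ$.

Finally, let $\mathfrak p:=(\varpi,x-[\lambda]y)\subset R$, so that $R/\mathfrak p=k[[y]]$.

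**III.2 PROPOSITION.** *There is a ring homomorphism $\rho:R\to T$ which sends $\varpi,x,y$ to $\varpi,x,y$ and whose restriction to $V$ is induced by a map $\iota$ as in lemma **III.1**. It satisfies $\rho^{-1}(\mathfrak P)=\mathfrak p$, and the induced map $k[[y]]\to O$ is the natural inclusion.*

*Proof.* Let $\Delta:=g\cdot(h-y^a)\in V[u^{1/p},y^{1/p}]$. By (3.1) and the relation $\varpi=g$, we have
$$
\varpi^p-\varpi y^a=f(x,y)+\Delta\qquad\text{in }T. \tag{3.2}
$$

Let $u^\mu y^\nu$ be a monomial of $\Delta$. Then $\mu>0$, and $\mu+\nu$ equals $d+d/p$ or $a+d/p=d+p-1/p$. In both cases $\mu+\nu\geq d+1$. The integer $i:=\max\{0,\lceil d-\nu\rceil\}$ therefore satisfies
$$
0\leq i\leq d,\qquad i<\mu,\qquad d-i\leq\nu .
$$
So $u^\mu y^\nu$ is the product of $u^iy^{d-i}$ with a monomial killed by $\theta$. Expanding $u^i=(x-[\lambda]y)^i$, we obtain
$$
\Delta=\sum_{i=0}^d\varepsilon_ix^iy^{d-i},\qquad\theta(\varepsilon_i)=0 .
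$$

Let $\iota$ be given by lemma **III.1** for these $\varepsilon_i$. As $T$ is $I$-adically complete, the composite $V\xrightarrow{\iota}\Lambda\to T$ extends to $V[[x,y]]$, with $x\mapsto x$ and $y\mapsto y$. The image of $F$ is $f(x,y)+\Delta+\varpi y^a-\varpi^p$, which is zero by (3.2). This defines $\rho$.

Since $\theta\iota=\mathrm{id}_V$, the composite $R\to T\to O$ sends $\sum v_{ij}x^iy^j$ to $\sum\overline v_{ij}\lambda^iy^{i+j}$. This proves the last assertions. $\square$

*Note.* There is no conflict with proposition **II.4**. The elements $\iota(c_i)$ involve only $u^{1/p}$ and $y^{1/p}$, but the images of the digits and of their $p$-power roots are not confined to any one $S_q$.

The map $\rho$ induces a morphism $T^\circ\to U$. We need three properties of it.

**III.3 LEMMA.**

*(i) Every surjective finite étale covering of $T^\circ$ has a section.*

*(ii) Let $\eta\in H^1(U,\mathcal O)$ be the class of the Čech cocycle $1/xy$. Its pull-back to $T^\circ$ is nonzero.*

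*(iii) Every $\mathfrak Q\in T^\circ$ lying above $\mathfrak p$ is contained in $\mathfrak P$.*

*Proof.* (i) The ring $S_\infty$ is Henselian local. By proposition **I.5**, the covering comes from $\operatorname{Spec}S_\infty\setminus \mathrm V(I)$. By a limit argument, it then comes from the punctured spectrum of some $S_q$. That scheme is simply connected by purity.

(ii) We have
$$
H^1(T^\circ,\mathcal O)=\varinjlim_nT/(x^n,y^n),\qquad T/(x^n,y^n)=\varinjlim_qS_q/(x^n,y^n).
$$
If the pull-back of $\eta$ were zero, we would have $(xy)^{n-1}\in(x^n,y^n)S_q$ for some $n$ and $q$. This is impossible, since $(x,y)$ is a regular sequence in the Noetherian local ring $S_q$.

(iii) Since $\varpi\in\mathfrak Q$, the preimage of $\mathfrak Q$ in $\Lambda$ defines a prime $\mathfrak Q'$ of $P$, which does not contain $(x,y)$. As $\Lambda\to T$ is surjective, it suffices to show that $\theta(\mathfrak Q')=0$.

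The prime $\mathfrak Q'$ contains $\overline g^{\,p}=\overline f(x,y)$. So it contains some $x-\lambda_jy$, and consequently $y\notin\mathfrak Q'$. Because $\mathfrak Q$ lies above $\mathfrak p$, it also contains $x-\overline\iota(\lambda)y$. Hence $\lambda_j-\overline\iota(\lambda)\in\mathfrak Q'$. This element has constant term $\lambda_j-\lambda$ and is not a unit, so $j=1$. We have shown that
$$
u\in\mathfrak Q',\qquad y\notin\mathfrak Q'.
$$

Now let $w\in P$ with $\theta(w)\neq0$. Then $\theta(w)$ is $y^\nu$ times a unit, for some $\nu\geq0$. Choose an integer $n>\nu$ and write
$$
w=\theta(w)+y^nw_1+uw_2+w_3,
$$
where $w_3$ is a *finite* sum of terms with positive exponent in $u$. The elements $uw_2$ and $w_3$ lie in $\mathfrak Q'$, whereas $\theta(w)+y^nw_1$ is $y^\nu$ times a unit. So $w\notin\mathfrak Q'$. $\square$

**III.4 THEOREM.** *Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\varpi$ and uncountable algebraically closed residue field. Let $a,d$ be as in (1.1), and let $f\in V[X,Y]$ be a generic form of degree $d$. Then*
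$$
R=V[[x,y]]/\big(f(x,y)+\varpi y^a-\varpi^p\big)
$$
*is a normal domain of dimension two, its punctured spectrum $U$ is simply connected, and $R$ has no regular covering.*

*Proof.* By propositions **I.2** and **II.4**, it remains to show that every connected finite étale covering $U'\to U$ has degree one.

The normalization $R'$ of $R$ in the function field of $U'$ is a complete local domain of dimension two, with punctured spectrum $U'$. By lemma **III.3**(i), there is a $U$-morphism
$$
\sigma:T^\circ\to U'.
$$

Let $\mathfrak q\in U'$ be any point above $\mathfrak p$. We claim that $\mathfrak q$ lies in the image of $\sigma$. Otherwise $T^\circ\to U$ factors through
$$
U'\setminus\{\mathfrak q\}=\operatorname{Spec}R'\setminus \mathrm V(\mathfrak q).
$$
The class $\eta$ vanishes on this scheme by proposition **I.4**, contrary to lemma **III.3**(ii).

So $\mathfrak q=\sigma(\mathfrak Q)$ for some $\mathfrak Q$, and $\mathfrak Q\subseteq\mathfrak P$ by lemma **III.3**(iii). Then $\sigma(\mathfrak P)$ is a specialization of $\mathfrak q$ lying above $\mathfrak p$. The fiber above $\mathfrak p$ is discrete, so $\mathfrak q=\sigma(\mathfrak P)$. This fiber therefore has a single point.

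By proposition **III.2**, its residue field satisfies
$$
k((y))=\kappa(\mathfrak p)\subseteq\kappa(\mathfrak q)\subseteq\operatorname{Frac}O,
$$
the composite being the natural inclusion. The field $\operatorname{Frac}O$ is the completion of the perfect closure $L$ of $k((y))$. Being Henselian, $L$ is separably closed in its completion. The finite separable extension $\kappa(\mathfrak q)$ of $k((y))$ is thus contained in $L$. As $L$ is purely inseparable over $k((y))$, we get $\kappa(\mathfrak q)=\kappa(\mathfrak p)$. Hence $U'\to U$ has degree one. $\square$

*Note.* The arguments apply equally to $V=k[[\varpi]]$, with $k_0=\overline{\mathbb F}_p$ and $\iota$ defined coefficientwise.

The singularity is algebraic, and the obstruction applies to coverings of the corresponding curve over $V$.

**III.5 COROLLARY.** *Let $\mathcal X:=\operatorname{Spec}V[x,y]/(F)$, and let $(\mathcal X',\xi)$ be an étale neighborhood of the point $(\varpi,x,y)$. If $\mathcal Y\to\mathcal X'$ is finite and surjective with $\mathcal Y$ integral, then $\mathcal Y$ is singular at every point above $\xi$.*

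*Proof.* The ring $\mathcal O_{\mathcal X',\xi}$ has completion $R$, so it is normal. By going down, the local ring of $\mathcal Y$ at a point above $\xi$ has dimension two. Its completion is therefore a finite extension of $R$, and is not regular by theorem **III.4**. $\square$

We end with two examples. The first gives the equations in the unramified case.

**III.6 EXAMPLE.** *Take $V=W(k)$, $\varpi=p$ and $k_0=\overline{\mathbb F}_p$.*

The least value of $m$ allowed by (1.1) is $16$ for $p=2$, $27$ for $p=3$, and $p^2$ for $p\geq5$. Writing $f_d$ for a generic form of degree $d$, the corresponding equations in $W(k)[[x,y]]$ are
$$
f_{29}(x,y)+2y^{16}=4,\qquad f_{77}(x,y)+3y^{54}=27,\qquad f_{p^3-p-1}(x,y)+p\,y^{p^3-p^2}=p^p .
$$
In each case $(p,x,y)$ is a minimal system of generators of the maximal ideal of $R$.

The second example shows that proposition **II.3** requires more of $\phi$ than having distinct roots.

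**III.7 EXAMPLE.** *Take $\phi:=X^d+Y^d$.*

Here $\phi_Y$ is a multiple of $Y^a$, so lemma **II.1** fails. Let $q:=p^2m$. Since $p\nmid d(p+1)$, there is a unit $\omega\in k[[s,t]]$ with
$$
\omega^{-d(p+1)}=1-t^{p^2-1}-s^dt^{p^2+p-1}.
$$
Put $x:=s^q\omega^{pm}$, $y:=t^p\omega^d$ and $\psi:=s^d/t$. Then $(x,y)$ is a system of parameters, and
$$
x^d/y^{pm}=\psi^q,\qquad y^{-p-1}=t^{-p(p+1)}-t^{-p-1}-\psi .
$$
It follows that
$$
\zeta:=t^{-p-1}+\psi+\psi^p+\cdots+\psi^{q/p}
$$
satisfies $\zeta^p-\zeta=\phi(x,y)/y^{pm}$. So $z:=y^m\zeta$ is an exact solution of $z^p-y^az=\phi(x,y)$. Being integral over $k[[s,t]]$, it belongs to $k[[s,t]]$.
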